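\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bG}{\mathbf G}
\newcommand{\hh}{\hat h}
\newcommand{\rf}{r_{\mathrm{fib}}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\essmin}{\operatorname{ess.min.}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}

\title[Bounded geometry for small points]{Bounded geometry for small points\\ in families of abelian varieties}
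\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA\to S$ be an abelian scheme over $\Qbar$. We show that for each $D$ there is an $\eps>0$ with the following property: for every subvariety $X\subset\cA$ of degree $\le D$ and every $t\le\eps$, the Zariski closure of the points of $X$ of N\'eron--Tate height $\le t$ has boundedly many components, of bounded degree. Nothing is assumed about the position of $X$ relative to the fibers or about the endomorphisms of $\cA$. We also prove the Relative Bogomolov Conjecture, with uniform constants, for all but finitely many subvarieties of each degree in the universal abelian variety over which the family is simple and non-isotrivial. For curves, this is the rank-one case of a conjecture of Zhang, up to finitely many possible exceptions in each degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:\cA\to S$ be an abelian scheme over a quasiprojective variety, defined over $\Qbar\subset\C$. The main example is the universal family $\fA_g$ of abelian varieties of dimension $g$, with a fixed polarization type and a level structure of level $\ge3$. We fix a projective embedding of $\cA$ to measure degrees, and a symmetric, relatively ample line bundle with fiberwise N\'eron--Tate height $\hh$. For a subvariety $X\subset\cA$ over $\Qbar$ and $t\ge0$, put
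$$X(t)=\{x\in X(\Qbar):\hh(x)\le t\}.$$
An irreducible $X$ will be called {\bf small} if $X(t)$ is Zariski dense in $X$ for all $t>0$. Let $g_X$ be the least relative dimension of an abelian subscheme, over a cover of $\pi(X)$, that contains a nonzero multiple of $X$. The Relative Bogomolov Conjecture \cite{DGH2,Ku2} asserts that every small $X$ has $\dim X\ge g_X$. It is open even for curves in $\fA_2$.

In this article we treat all subvarieties of a given degree at once. We prove the uniformity that the conjecture leads one to expect, without knowing which subvarieties are small.

\begin{theorem}\label{main1}
Given $\cA$ and $D\ge1$, there are $\eps>0$, $N$ and $B$ with the following property. If $X\subset\cA$ is a subvariety over $\Qbar$ of degree $\le D$ and $0\le t\le\eps$, then the Zariski closure of $X(t)$ is a union of at most $N$ irreducible varieties of degree $\le B$.
\end{theorem}

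We call an irreducible $X\subset\fA_g$ {\bf simple} if $\pi(X)$ is not a point, the generic fiber of $\fA_g$ over $\pi(X)$ is geometrically simple, and $X$ does not lie in a torsion multisection. Then $g_X=g$, so the conjecture says that no simple $X$ of dimension $<g$ is small.

\begin{theorem}\label{main2}
Given $g\ge2$ and $D\ge1$, only finitely many simple subvarieties of $\fA_g$ of dimension $<g$ and degree $\le D$ are small.
\end{theorem}

\begin{example}
Zhang \cite[\S4]{Zh2} conjectured in particular that a non-torsion section of a simple, non-isotrivial abelian scheme of dimension $\ge2$ over a curve has only finitely many specializations of sufficiently small height. Theorem \ref{main2} proves this for all but finitely many curves of each degree in $\fA_g$.

For instance, let $f(x,s)\in\Qbar[x,s]$ be monic and squarefree of degree $2g+2\ge6$ in $x$, and of degree $\le k$ in $s$. Let $P_s$ be the difference of the two points at infinity on $y^2=f(x,s)$. The points $P_s$ trace out a curve in $\fA_g$ whose degree is bounded in terms of $g$ and $k$. Suppose that this curve is simple and is not on a certain finite list depending on $g$ and $k$. By Theorem \ref{main3} below, at most $N(g,k)$ values of $s$ satisfy $\hh(P_s)\le\eps(g,k)$.
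\end{example}

\begin{example}\label{sharp}
A simple $X$ of dimension $\ge g$ has a generically submersive Betti map \cite{Ga2}, so its torsion points are dense. The condition $\dim X<g$ is therefore needed in Theorem \ref{main2}. If $X_0\subset\cA$ is small and $z$ is a point of a fixed elliptic curve, then the points of height $\le t$ in $X_0\times\{z\}$ are dense for $t>\hh(z)$ and absent for $t<\hh(z)$. So the closure in Theorem \ref{main1} can jump at arbitrarily small positive values of $t$.
\end{example}

Both theorems have sharper forms. Let $h(X)\ge0$ be a Weil height of the Chow point of $X$, and let $\essmin(X)$ be the infimum of the $t$ for which $X(t)$ is Zariski dense.

\begin{theorem}\label{main3}
Given $g\ge2$ and $D\ge1$, there are $\eps>0$ and $B$ such that, for all but finitely many simple $X\subset\fA_g$ of dimension $<g$ and degree $\le D$, the set
$$\{x\in X(\Qbar):\hh(x)\le\eps\max\{1,h(X)\}\}$$
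lies in a proper subvariety of $X$ of degree $\le B$.
\end{theorem}

To treat subvarieties that need not be simple, we use {\bf pairs} $(A,P)$, consisting of an abelian scheme and a section over a variety $Y$. The conjecture makes sense for pairs. We say that $(A,P)$ is a {\bf quotient} of $X$ if, over a generically finite cover of $X$, there are a dominant map to $Y$ and a surjective homomorphism from the pullback of $\cA$ to that of $A$ which sends the tautological section to a nonzero rational multiple of $P$.

\begin{theorem}\label{main4}
Given $\cA$ and $D\ge1$, there are $\eps>0$ and a finite, possibly empty, list of pairs violating the Relative Bogomolov Conjecture such that the following hold for every irreducible $X\subset\cA$ of degree $\le D$.
\begin{enumerate}
\item If $\cA$ has no nonzero isotrivial factor over $\pi(X)$, then $\essmin(X)=0$ or $\essmin(X)\ge\eps$.
\item If $X$ violates the conjecture, then a pair on the list is a quotient of $X$.
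\end{enumerate}
\end{theorem}

\subsection{History and context}
When $S$ is a point, the conjecture is the theorem of Ullmo \cite{Ul} and Zhang \cite{Zh1}. Uniform bounds for subvarieties {\em contained in a fiber} of $\fA_g$ are due to Dimitrov--Gao--Habegger \cite{DGH1}, K\"uhne \cite{Ku1} and Yuan \cite{Yu} for curves, and to Gao--Ge--K\"uhne \cite{GGK} in general. They have since been extended to semiabelian varieties \cite{Hu,HLY}. The Ullmo--Zhang method rests on subtracting points of $X$ from one another, which cannot be done for points in different fibers.

For subvarieties transverse to the fibers, the torsion analogue of the conjecture was proved by Masser--Zannier for curves \cite{MZ} and by Gao--Habegger in general \cite{GH}. The case $t=0$ of Theorem \ref{main1} should be regarded as a consequence of the latter work, though our proof does not use it. For small points, DeMarco--Mavraki \cite{DM1,DM2} treated curves in products of elliptic surfaces, and K\"uhne \cite{Ku2} proved the conjecture for fibered products of elliptic families. As K\"uhne explains, his argument needs the product structure and does not apply to simple families. The general conjecture is recorded as open in \cite{Xu}. Our theorems include simple families with no extra endomorphisms.

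Our approach comes from the work of DeMarco--Mavraki--Ye \cite{DMY} on postcritically finite maps, which builds on Mavraki--Schmidt \cite{MS}. They obtain uniform bounds and finiteness for special subvarieties of the moduli space of rational maps without classifying those subvarieties. They pass to a fiber power of a family of subvarieties, equidistribute one sequence of small points with respect to two heights, and distinguish the two limit measures by rescaling at a well-chosen point. This suits the present problem, because a fiber power carries many polarizations even when $\cA$ has only one.

\begin{remark}
We do not prove the Relative Bogomolov Conjecture. It is equivalent to the emptiness of all the lists in Theorem \ref{main4}, and our method gives no information about a subvariety considered in isolation.
\end{remark}

\subsection{Proof strategy}
Let $p:\cX\to V$ be a family of irreducible varieties $X_\la$, and let $(A,P)$ be a pair over $\cX$. Write $r(A)$ for the generic complex rank of the Betti map of $P$, and $\rf(A)$ for its generic rank along the fibers of $p$. The inequality $r(A)>\rf(A)$ says that the image of $X_\la$ under the Betti map moves with $\la$. All the theorems above are deduced from the following one, in which $\cX^m_V$ is the $m$-th fiber power.

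\begin{theorem}\label{relative}
Let $\cX\to V$ and $(A,P)$ be defined over $\Qbar$. Assume that $\rf(A/A')>0$ for every abelian subscheme $A'\ne A$, and that $r(A)>\rf(A)$. Then there are $m\ge1$ and $\eps>0$ for which
$$\Big\{(x_1,\dots,x_m)\in\cX^m_V(\Qbar):\ \sum_{i=1}^m\hh(P(x_i))\le\eps\Big\}$$
is not Zariski dense in $\cX^m_V$.
\end{theorem}

Suppose that the conclusion fails. In Section \ref{measures} we give the $m$ factors different weights and compare the resulting equidistribution measures. Restricting the comparison to the fibers, we find that the normal velocity of $X_\la$, measured with the Betti form, has the same length at every point of $X_\la$.

In Section \ref{proof} we show that this length is zero. The rescaling in \cite{DMY} uses repelling and parabolic cycles. Ours uses a one-parameter subgroup of the algebraic monodromy group of $X_\la$, which contracts the real factors of $A$ whose Hodge structure varies along $X_\la$. To make this subgroup act, we separate holomorphic from antiholomorphic variables, a device of Andr\'e--Corvaja--Zannier \cite[\S5.2]{ACZ} that is also used in \cite{DM2,Ku2}. The remaining real factors are handled by a symmetry of Betti ranks, which follows from the mixed Ax--Schanuel theorem, and by a form of the Ullmo--Zhang argument. Section \ref{final} contains the deduction of the main theorems.

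\subsection{Questions}
The exceptional sets come from a Noetherian induction, and we cannot bound their size.

\begin{question}
Can $\eps$, $B$ and the number of exceptions in Theorem \ref{main3} be bounded effectively in terms of $g$ and $D$?
\end{question}

\begin{question}
Does Theorem \ref{main1} hold for subvarieties of semiabelian schemes?
\end{question}

\section{Background on abelian schemes and their sections}

We collect here the results that we use from the literature, and prove a formula for the Betti rank of a real factor of an abelian scheme. A property holds at a {\bf very general} point if it holds outside a countable union of nowhere dense sets.

\subsection{Pairs and heights}\label{pairs}
From now on, a pair $(A,P)$ over a smooth irreducible variety $Y$ consists of an abelian scheme $A\to Y$, a rational multiple of a polarization, and an element $P\in A(Y)\otimes\Q$. We write $\dim A$ for the relative dimension. Over $\Qbar$ we abbreviate $\hh(P(y))$ to $\hh(y)$, and we define $Y(t)$ and smallness as before. A subvariety of $\cA$ gives a pair over its smooth locus, namely the pullback of $\cA$ with its tautological section.

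To {\bf shrink} $Y$ is to replace it by a connected finite \'etale cover of a dense open subset. This does not affect smallness. We always shrink so that all endomorphisms of the geometric generic fiber are defined over $Y$, and we put $E=\End(A)\otimes\R$. The words symmetric and positive refer to the Rosati involution on $E$.

An abelian subscheme $A'$ corresponds to a symmetric idempotent $e_{A'}\in\End(A)\otimes\Q$. We identify $A/A'$ up to isogeny with the orthogonal complement of $A'$. Then $(A',e_{A'}P)$ and $(A/A',P)$ are pairs, and
\begin{equation}\label{add}
\hh=\hh_{A'}+\hh_{A/A'}.
\end{equation}
We say that $P$ {\bf generates} $A$ if its image in every nonzero quotient is nonzero. After shrinking and clearing denominators, a pair has a modular map $\iota_A:Y\to\fA_{\dim A}$, and $\hh$ factors through $\iota_A$.

\subsection{The Betti map and its rank}
On the universal cover $\widetilde Y$, the spaces $H_1(A_y,\R)$ are identified with a single space $H$, carrying the symplectic form $Q$ of the polarization. The Hodge structure at $y$ is given by a complex structure $J_y$ on $H$, or by a subspace $F_y\subset H_\C$. We have
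$$\Lie A_y=(H,J_y)=H_\C/F_y,$$
with a positive Hermitian form $\langle\cdot,\cdot\rangle$. A logarithm of $P$ is a real-analytic map $b:\widetilde Y\to H$, the {\bf Betti map}.

The affine subspace $\Pi_y=b(y)+F_y$ of $H_\C$ depends holomorphically on $y$. A tangent vector to the variety of affine subspaces, at a point $\Pi$ with direction $F$, is an affine map $\Pi\to H_\C/F$. Differentiating the relation $b(y)\in\Pi_y$ gives
\begin{equation}\label{velocity}
db_y(u)=(\partial_u\Pi)(b(y)),\qquad u\in T_yY.
\end{equation}
In particular $db_y:T_yY\to\Lie A_y$ is $\C$-linear. For an idempotent $e\in E$, let $r(e)$ be the maximal complex rank of $e\circ db_y$. It is attained on a dense open set. We write $r(A)=r(1)$ and $r(A/A')=r(1-e_{A'})$.

\begin{theorem}[{Gao \cite[Theorem 1.1]{Ga2}}]\label{gao}
If $P$ generates $A$, then
$$r(A)=\min_{A'}\big(\dim\iota_{A/A'}(Y)+\dim A'\big),$$
where $A'$ runs over the abelian subschemes of $A$.
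\end{theorem}

\subsection{Monodromy}
The group $\pi_1(Y)$ acts on $H$ by affine maps, and $b$ and $\Pi$ are equivariant. Let $\bG$ be the identity component of the Zariski closure of its image, and let $G$ be the linear part of $\bG$. If $y$ is Hodge generic, then $\End(A_y)\otimes\Q=\End(A)\otimes\Q$. The normality theorem of Deligne and Andr\'e \cite[Theorem 1]{An} gives the following.
\begin{itemize}
\item[(M1)] At a Hodge generic point, $G$ is a semisimple normal subgroup of the Hodge group.
\item[(M2)] The translations in $\bG(\R)$ form the space $H_1(A',\R)$ for an abelian subscheme $A'$, and $b$ is constant modulo this space.
\end{itemize}
For (M2), note that the translations form the unipotent radical of $\bG$. They are therefore normalized by the Mumford--Tate group of the mixed Hodge structure of $P$, and so form a Hodge substructure. Modulo them, $\bG$ is semisimple and has a fixed point. By the theorem of the fixed part, the invariants form a constant mixed Hodge structure. The map $b$ is its real splitting, so it is constant.

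We use the mixed Ax--Schanuel theorem in the following form. It is due to Gao \cite{Ga1}; see \cite[Theorem 1.1]{GK} and the paragraph that follows it.

\begin{theorem}\label{AS}
Let $\Lambda$ be a connected complex submanifold of a simply connected open subset of $Y(\C)$, and assume that $\Lambda$ is Zariski dense in $Y$. Let $\mathcal D$ be the $\bG(\R)^+$-orbit containing $\Pi(\Lambda)$. If $\Pi(\Lambda)$ lies in an algebraic variety that meets $\mathcal D$ in codimension $k$, then $\dim Y-\dim\Lambda\ge k$.
\end{theorem}

The center of $\End(A)\otimes\Q$ is a product of fields, one for each isotypic factor of $A$. Let $\Sigma_i$ be the set of real places of the maximal totally real subfield of the $i$-th field, and let $\Sigma=\bigsqcup_i\Sigma_i$. The primitive central idempotents $e_\sigma$ of $E$ are indexed by $\sigma\in\Sigma$. For $I\subset\Sigma$ we put $e_I=\sum_{\sigma\in I}e_\sigma$. The proof of the next result adapts the method of \cite{Ga2}.

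\begin{proposition}\label{symmetry}
For a pair over $\C$ and $I\subset\Sigma$,
\begin{equation}\label{rank}
r(e_I)=\min_{A'}\big(r(A/A')+\dim_\C e_I\Lie A'\big).
\end{equation}
Consequently $r(e_I)$ depends only on the numbers $|I\cap\Sigma_i|$.
\end{proposition}

\begin{proof}
Write $e=e_I$. The inequality $\le$ holds because $e$ induces a map from $\Lie(A/A')$ onto $e\Lie A/e\Lie A'$.

For the converse, choose a Hodge generic point $y$ at which $e\circ db$ and all the maps $(1-e_{A'})\circ db$ have maximal rank. Near $y$, the level set of $e\circ b$ is a complex submanifold $\Lambda$ of codimension $r(e)$. Let $Z$ be its Zariski closure, and apply (M2) to the smooth locus of $Z$. Very general points of $Z$ are Hodge generic in $Y$, because $y\in Z$. So the translations in the group $\bG$ of $Z$ form $H_1(A',\R)$ for an abelian subscheme $A'$ defined over all of $Y$. Since $(1-e_{A'})b$ is locally constant on the smooth locus of $Z$, our choice of $y$ gives
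$$\dim Z\le\dim Y-r(A/A').$$

In the coordinates $(J,b)$, the orbit $\mathcal D$ attached to $Z$ is the product of a $G(\R)^+$-orbit and a coset of $H_1(A',\R)$. Thus the condition $eb=eb(y)$ has complex codimension $\dim e\Lie A'$ in $\mathcal D$. It is algebraic, as it says that $e\Pi$ contains $eb(y)$. Theorem \ref{AS}, applied to a piece of $\Lambda$ in the smooth locus of $Z$, gives $\dim Z-\dim\Lambda\ge\dim e\Lie A'$. Hence
$$r(e)=\dim Y-\dim\Lambda\ge r(A/A')+\dim e\Lie A',$$
which proves \eqref{rank}.

The $i$-th isotypic part of $H_1(A',\Q)$ is a vector space over the $i$-th totally real field. So $\dim e_\sigma\Lie A'$ is the same for all $\sigma\in\Sigma_i$, and the last assertion follows.
\end{proof}

\subsection{Equidistribution and the height inequality}
The {\bf Betti form} of a pair is the semipositive $(1,1)$-form $\omega$ associated with $\langle db,db\rangle$. The pair is {\bf non-degenerate} if $r(A)=\dim Y$.

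\begin{theorem}\label{equi}
Let $(A,P)$ be a non-degenerate pair over a variety $Y$ of dimension $n$, defined over a number field $K\subset\C$.
\begin{enumerate}
\item \cite[Theorem 1]{Ku1}, \cite[Theorem 6.2.3]{YZ}. If $(y_k)$ is a generic sequence in $Y(\Qbar)$ with $\hh(y_k)\to0$, then the Galois orbits of the $y_k$ over $K$ equidistribute to the probability measure proportional to $\omega^n$.
\item \cite{DGH1}, \cite[Theorem 1.3.2]{YZ}. For any Weil height $h$ on $Y$ there are $c_1,c_2>0$ with $\hh\ge c_1h-c_2$ on a dense Zariski-open subset.
\end{enumerate}
\end{theorem}

\subsection{Families and fiber powers}\label{families}
A {\bf family} is a smooth surjective morphism $p:\cX\to V$ of smooth irreducible varieties with irreducible fibers $X_\la$. When we shrink $\cX$, we shrink $V$ as well so as to obtain a family again. For a pair over $\cX$, let $\rf(e)$ be the maximal rank of $e\circ db$ on the tangent spaces of the fibers. A very general fiber has the same endomorphisms and abelian subschemes as $\cX$. It also attains the ranks $\rf(e)$ for any prescribed countable set of idempotents $e$.

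The fiber power $\cX^m_V$ carries the pair
$$A_1\times\dots\times A_m,\qquad (P(x_1),\dots,P(x_m)),$$
where $A_i$ is the pullback of $A$ by the $i$-th projection. Its height is $\sum_i\hh(x_i)$.

Degrees in the fibers are measured in any projective embedding of $\cX$. The property of having bounded degree does not depend on the embedding, and it is preserved under the images and preimages that occur when we shrink. The following is a form of \cite[Lemma 4.3]{GGK}.

\begin{lemma}\label{slice}
Let $Z\subsetneq\cX^m_V$ be closed. There are a dense open $U\subset V$ and a constant $B$ such that, for $\la\in U$, every subset $\Omega\subset X_\la$ with $\Omega^m\subset Z$ lies in a proper subvariety of $X_\la$ of degree $\le B$.
\end{lemma}

\begin{proof}
Choose a multihomogeneous polynomial $f$ that vanishes on $Z$ but not on $\cX^m_V$. Let $U$ be a dense open set of $\la$ for which $f$ does not vanish identically on $X_\la^m$. Take $j\ge0$ maximal such that, for some $x_1,\dots,x_j\in\Omega$, the polynomial $f$ does not vanish identically on $\{(x_1,\dots,x_j)\}\times X_\la^{m-j}$. Then $j<m$. For suitable $x_{j+2},\dots,x_m\in X_\la$, we obtain a polynomial in $x_{j+1}$ of bounded degree that is not identically zero on $X_\la$. By maximality of $j$, it vanishes on $\Omega$.
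\end{proof}

\section{Betti measures on $\cX_V^m$}\label{measures}

In this section we turn smallness into differential-geometric identities, first for a single pair and then for the fiber powers of a family.

\subsection{Measures on a small variety}
For a pair over $Y$, put $\cT_y=db(T_yY)$, and let $Y^0\subset Y(\C)$ be the dense open set where $\dim\cT_y=r(A)$. For symmetric $e\in E$, let $e[y]$ be the compression of $e$ to $\cT_y$, that is, $e$ followed by orthogonal projection to $\cT_y$. The next proposition extends a comparison of measures made in \cite{Ku2} for products of elliptic families. It does not require non-degeneracy.

\begin{proposition}\label{constant}
If $Y$ is small and $e\in E$ is symmetric, then the characteristic polynomial of $e[y]$ is independent of $y\in Y^0$.
\end{proposition}

\begin{proof}
It suffices to show that $\det e[y]$ is constant when $e$ is positive, since we may apply this to $1+se$ for small $s$. By continuity in $e$ and $y$, we may assume that $e$ is rational, and we may shrink $Y$. Replacing $A$ by the abelian subscheme that $P$ generates, and $e$ by its compression to that subscheme, we may assume that $P$ generates $A$.

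Let $A'$ attain the minimum in Theorem \ref{gao}, and let $Y'$ be a smooth dense open subset of $\iota_{A/A'}(Y)$. Then
$$r(A)\le r(A/A')+\dim A'\le\dim Y'+\dim A'=r(A).$$
So the pair induced on $Y'$ is non-degenerate, and $\cT_y\supset\Lie A'_y$ for $y\in Y^0$. It is small by \eqref{add}.

The forms $\langle\cdot,\cdot\rangle$ and $\langle e\,\cdot,\cdot\rangle$ induce quotient forms on $\Lie(A/A')$. These are rational multiples of polarizations of $A/A'$, and after shrinking they descend to $Y'$. Let $\omega$ and $\omega_e$ be their Betti forms, and let $n=\dim Y'$. Then $\det e[y]$ is the product of two factors. The first is the determinant of the compression of $e$ to $\Lie A'$, which is constant. The second is the ratio $\omega_e^n/\omega^n$ at the image of $y$.

The two polarizations define comparable heights on $Y'$, so a generic small sequence for one is small for the other. By Theorem \ref{equi}(1), the measures $\omega_e^n$ and $\omega^n$ are proportional. Thus the second factor is constant too.
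\end{proof}

\subsection{Measures on the fiber powers}
Now let $(A,P)$ be a pair over a family $p:\cX\to V$. For $x\in X_\la$ we write $\cT^{\mathrm{fib}}_x=db(T_xX_\la)$, and we let $\cX^0$ be the dense open set where this space has dimension $\rf(A)$. Given a semipositive Hermitian operator $f$ on $\Lie A_x$, define a Hermitian form on $T_\la V$ by
\begin{equation}\label{q}
q_x^f(v)=\inf\{\langle f\,db(w),db(w)\rangle:\ w\in T_x\cX,\ dp(w)=v\}.
\end{equation}
This is the squared length of the normal velocity of $X_\la$ in the direction $v$. If $f$ is positive, the kernel $K_x$ of $q_x^f$ does not depend on $f$. If $f$ is a symmetric idempotent of $E$, then at a very general point
\begin{equation}\label{qrank}
\operatorname{rank}q_x^f=r(f)-\rf(f).
\end{equation}

\begin{proposition}\label{two}
Assume that $\cX^m_V$ is small for every $m$. Then the following hold for all $\la$ in a dense open subset of $V(\C)$.
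\begin{enumerate}
\item For every positive symmetric $e\in E$, the form $q_x^e$ is independent of $x\in X_\la\cap\cX^0$.
\item If $A$ is the pullback of an abelian scheme over $V$, then the subspace $\cT_x^{\mathrm{fib}}\subset\Lie A_\la$ is independent of $x\in X_\la\cap\cX^0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y=(x_1,\dots,x_m)$ be a point of $Y=\cX^m_V$ over $\la$, with all $x_i\in\cX^0$. Then $\cT_y$ contains $\bigoplus_i\cT^{\mathrm{fib}}_{x_i}$, with quotient $T_\la V/\bigcap_iK_{x_i}$. Let $\kappa$ be the least dimension of such an intersection $\bigcap_iK_{x_i}$, over all $m$ and all such $y$. Choose $m\ge3$ so that $\kappa$ is attained by some tuple of $m-2$ points. The tuples $(x_3,\dots,x_m)$ that attain it form a dense open set, whose image in $V(\C)$ is dense and open.

Fix such a tuple, lying over $\la$, and put $K=\bigcap_{i\ge3}K_{x_i}$. By minimality, $K\subset K_x$ for all $x\in X_\la\cap\cX^0$. Therefore $y=(x_1,x_2,x_3,\dots,x_m)$ lies in $Y^0$ for {\em every} choice of $x_1,x_2\in X_\la\cap\cX^0$, including $x_1=x_2$.

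(1) For $|s|<1$, consider the positive symmetric endomorphism
$$e_s=\big((1+s)e,\ (1-s)e,\ e,\dots,e\big)$$
of $A_1\times\dots\times A_m$. Put $q=\sum_iq^e_{x_i}$, which is positive definite on $T_\la V/K$. Computing Gram determinants on the subspace $\bigoplus_i\cT^{\mathrm{fib}}_{x_i}$ and on the quotient, we find
$$\frac{\det e_s[y]}{\det e_0[y]}=(1-s^2)^{\rf(A)}\;\frac{\det\big(q+s(q^e_{x_1}-q^e_{x_2})\big)}{\det q}.$$
By Proposition \ref{constant}, the left side does not depend on $y$. The last fraction equals $1$ when $x_1=x_2$, so it equals $1$ for all $x_1,x_2$ and all $s$. Hence every eigenvalue of the Hermitian form $q^e_{x_1}-q^e_{x_2}$ relative to $q$ is zero, and $q^e_{x_1}=q^e_{x_2}$.

(2) In this case the exchange $\tau$ of the first two factors is a symmetric involution of $A_1\times\dots\times A_m$. When $x_1=x_2$, it preserves $\cT_y$, so the eigenvalues of $\tau[y]$ are $\pm1$. By Proposition \ref{constant}, they are $\pm1$ for all $x_1,x_2$. Since $\tau$ is unitary, it then preserves $\cT_y$ for all $x_1,x_2$.

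A vector of $\cT_y$ whose components of index $\ge3$ vanish comes from a direction $v\in K$. It follows that $\cT_y\cap\Lie A_i=\cT^{\mathrm{fib}}_{x_i}$ for $i=1,2$. These two spaces are exchanged by $\tau$, so they are equal.
\end{proof}

\section{Proof of Theorem \ref{relative}}\label{proof}

Assume that $\rf(A/A')>0$ for all $A'\ne A$, and that $\cX^m_V$ is small for every $m$. We will show that $r(A)=\rf(A)$. Put
$$\delta(I)=r(e_I)-\rf(e_I),\qquad I\subset\Sigma,$$
so that the goal is $\delta(\Sigma)=0$.

Fix a very general point $x\in\cX(\C)$. Let $\la=p(x)$, $X=X_\la$ and $J=J_x$. In this section $\bG$ and $G$ denote the monodromy groups of the fiber $X$. By (M2) and our assumption on the quotients of $A$,
\begin{equation}\label{translations}
\bG(\R)\text{ contains all translations of }H.
\end{equation}
By Proposition \ref{symmetry}, applied to $\cX$ and to $X$,
\begin{equation}\label{sym}
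\delta(I)\text{ depends only on the numbers }|I\cap\Sigma_i|.
\end{equation}

We first construct the rescaling. Let $\mathfrak h$ be the real Lie algebra of the Hodge group at $x$; it contains $J$. By (M1), $\mathfrak h$ is a direct sum of ideals $\mathfrak g\oplus\mathfrak g'$, where $\mathfrak g$ is the Lie algebra of $G(\R)$. Write $J=J_1+J_2$ accordingly, and put
$$\Theta=-JJ_1.$$
The element $J_1$ commutes with $J$ and with $E$, and it is infinitesimally symplectic. So $\Theta$ is a Hermitian operator on $\Lie A_x$ that commutes with $E$, and $J_1=i\Theta$ on $\Lie A_x$.

\begin{lemma}\label{weights}
On each space $e_\sigma H$, the operator $\Theta$ is either zero or positive definite. If it is zero for all $\sigma\in\Sigma_i$, then the $i$-th isotypic factor of $A$ is isotrivial along $X$.
\end{lemma}

\begin{proof}
The commutant of $\mathfrak h$ in $\End(H)$ is $E$. So $e_\sigma H_\C$ is a sum of copies of an irreducible $\mathfrak h_\C$-module $W$ and of its conjugate. If $J_1$ vanishes on $W$, it vanishes on $e_\sigma H$.

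Suppose that it does not. The module $W$ is the tensor product of a $\mathfrak g_\C$-module and a $\mathfrak g'_\C$-module. So the eigenvalues of $J$ on $W$ are all the sums of an eigenvalue of $J_1$ and one of $J_2$. As $\mathfrak g$ is semisimple, $J_1$ has trace zero on $W$, and therefore has at least two eigenvalues. But $J$ has only the eigenvalues $\pm i$. Hence $J_2$ is scalar on $W$, and $J_1$ has exactly two eigenvalues: $i\alpha$ where $J=i$, and $i(\alpha-2)$ where $J=-i$. The trace condition forces $0<\alpha<2$. The eigenvalues of $\Theta$ on $W$ are $\alpha$ and $2-\alpha$, and both are positive.

If $J_1$ vanishes on an isotypic factor, then $J$ commutes with $G$ on that factor. Over a finite cover of $X$, it therefore extends to a flat endomorphism. By the theorem of the fixed part, this endomorphism commutes with $J_{x'}$ at every point $x'$. Then $J^{-1}J_{x'}$ is a continuous family of involutions that equals $1$ at $x$. So $J_{x'}=J$ everywhere.
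\end{proof}

By Proposition \ref{two}(1), the length of the normal velocity is constant along $X$. The next lemma shows that it is then unchanged when we rescale the metric at the single point $x$.

\begin{lemma}\label{zoom}
For every positive symmetric $e\in E$ and every $s\in\R$,
$$q_x^{\,e\exp(s\Theta)}=q_x^{\,e}.$$
\end{lemma}

\begin{proof}
Fix $v\in T_\la V$, and put $c=q^e_x(v)$ and $r=\rf(A)$. Choose rational sections $u_0,\dots,u_r$ of $T\cX|_X$ that are regular at $x$, with the following properties. The section $u_0$ lifts $v$. The sections $u_1,\dots,u_r$ are tangent to $X$, and their images under $db_x$ form a basis of $\cT_x^{\mathrm{fib}}$. We delete their poles from $X$, which does not change $\bG$.

Let $M$ be the Gram matrix
$$M_{kl}=\langle e\,db(u_k),db(u_l)\rangle,\qquad 0\le k,l\le r,$$
and let $M'$ be its submatrix with $k,l\ge1$. Where $\det M'\ne0$, we have $q^e(v)=\det M/\det M'$. So Proposition \ref{two}(1) gives
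\begin{equation}\label{gram}
\det M=c\det M'\quad\text{on }X.
\end{equation}

We now separate the holomorphic and antiholomorphic variables in \eqref{gram}. Consider tuples $j=(\Pi,\xi_0,\dots,\xi_r)$, where $\Pi\subset H_\C$ is an affine subspace of dimension $\dim A$ with direction $F$, and the $\xi_k$ are tangent vectors at $\Pi$. Let $j$ and $j'$ be two such tuples with $F\oplus\overline{F'}=H_\C$. Then $\Pi$ and $\overline{\Pi'}$ meet in a single point $z$, and we may regard
$$\xi_k(z)\in H_\C/F\cong\overline{F'},\qquad\overline{\xi'_l}(z)\in H_\C/\overline{F'}\cong F$$
as vectors of $H_\C$. Define
$$M(j,\overline{j'})_{kl}=c_0\,Q\big(e\,\xi_k(z),\ \overline{\xi'_l}(z)\big),$$
where $c_0$ is the constant that expresses $\langle\cdot,\cdot\rangle$ in terms of $Q$. This matrix is a rational function of $(j,\overline{j'})$. So is $\Phi=\det M-c\det M'$.

The map $j(x')=(\Pi_{x'},\partial_{u_0}\Pi,\dots,\partial_{u_r}\Pi)$ is holomorphic on $\widetilde X$ and equivariant under $\pi_1(X)$. For the pair $\big(j(x'),\overline{j(x')}\big)$, the point $z$ is $b(x')$. By \eqref{velocity}, the matrix just defined is then the Gram matrix $M$ at $x'$.

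Any two points $F,F'$ of Siegel space satisfy $F\oplus\overline{F'}=H_\C$. So $\Phi\big(j(x'),\overline{j(x'')}\big)$ is holomorphic in $x'$ and antiholomorphic in $x''$ on all of $\widetilde X\times\widetilde X$. It vanishes on the diagonal by \eqref{gram}, so it vanishes identically. Taking $x'=x$ and letting $x''$ run over the $\pi_1(X)$-orbit of $x$, we obtain
$$\Phi\big(j(x),\ \gamma\cdot\overline{j(x)}\big)=0$$
for all $\gamma$ in the monodromy group. By Zariski density, this holds for all $\gamma\in\bG(\R)$.

By \eqref{translations}, $\bG(\R)$ contains the maps
$$\gamma_\theta(z)=b(x)+\exp(\theta J_1)(z-b(x)),\qquad\theta\in\R.$$
These preserve $\Pi_x$ and fix $b(x)$. They multiply the value at $b(x)$ of each tangent vector by $\exp(\theta J_1)=\exp(i\theta\Theta)$. Therefore the identity $\det M=c\det M'$ holds at $x$ with $e$ replaced by $e\exp(-i\theta\Theta)$. Both sides are entire functions of $\theta$, so we may take $\theta=is$. The operator $e\exp(s\Theta)$ is positive, so $\det M'\ne0$ for it. The identity then says that $q_x^{\,e\exp(s\Theta)}(v)=c$.
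\end{proof}

We return to the proof of the theorem. Let $I_0\subset\Sigma$ be the set of $\sigma$ for which $\Theta$ vanishes on $e_\sigma H$. By Lemma \ref{weights}, the operators $e\exp(s\Theta)$ decrease to $e\,e_{I_0}$ as $s\to-\infty$. The infimum in \eqref{q} commutes with decreasing limits, so Lemma \ref{zoom} gives $q_x^e=q_x^{e\,e_{I_0}}$. Now take $e=e_I+\eta(1-e_I)$ and let $\eta$ decrease to $0$. We get $q_x^{e_I}=q_x^{e_{I\cap I_0}}$, and \eqref{qrank} yields
\begin{equation}\label{drop}
\delta(I)=\delta(I\cap I_0)\qquad\text{for all }I\subset\Sigma.
\end{equation}

Let $A_{\mathrm{iso}}$ be the sum of the isotypic factors of $A$ that are isotrivial along $X$, and let $\Sigma_{\mathrm{iso}}$ be the union of the corresponding sets $\Sigma_i$. Suppose that $I$ meets one of the other sets $\Sigma_i$. By Lemma \ref{weights}, there is a place $\sigma\in\Sigma_i\setminus I_0$. By \eqref{sym}, we may permute $\Sigma_i$ so that $\sigma\in I$, without changing $\delta(I)$. Then \eqref{drop} gives $\delta(I)=\delta(I\setminus\{\sigma\})$. Removing places one at a time in this way, we conclude that
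$$\delta(\Sigma)=\delta(\Sigma_{\mathrm{iso}})=r(A_{\mathrm{iso}})-\rf(A_{\mathrm{iso}}).$$

It remains to treat $A_{\mathrm{iso}}$. It is isotrivial along a very general fiber, so after shrinking it is pulled back from $V$. By \eqref{add}, all fiber powers are small for the pair that it carries. Proposition \ref{two}(2) shows that, along a very general fiber, the differential of its Betti map has a constant image $\cT$ on a dense set. The Betti map of this fiber therefore takes values in a coset of $\cT$, and its monodromy consists of translations by vectors of $\cT$. By \eqref{translations}, $\cT=\Lie A_{\mathrm{iso}}$. Hence
$$\rf(A_{\mathrm{iso}})=\dim A_{\mathrm{iso}}\ge r(A_{\mathrm{iso}}),$$
and $\delta(\Sigma)=0$. This proves Theorem \ref{relative}.\qed

\section{Proofs of Theorems \ref{main1}, \ref{main2}, \ref{main3}, and \ref{main4}}\label{final}

Theorem \ref{relative} deals with families whose Betti image moves. We first show that the small points in any other family are controlled by a single pair.

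\begin{lemma}\label{still}
Let $(A,P)$ be a pair over a family $\cX\to V$, defined over $\Qbar$. Assume that $P$ generates $A$ and that $r(A)=\rf(A)$. Let $A'$ attain the minimum in Theorem \ref{gao}, and shrink so that $\varphi=\iota_{A/A'}$ maps $\cX$ dominantly to a smooth variety $Y'$. Then there is a dense open $U\subset V$ such that, for $\la\in U(\Qbar)$ and $t\ge0$:
\begin{enumerate}
\item $\varphi|_{X_\la}$ is dominant and maps $X_\la(t)$ into $Y'(t)$;
\item if $Y'(t)$ is Zariski dense in $Y'$, then $X_\la(t)$ is Zariski dense in $X_\la$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the locally defined map $\Psi=(\varphi,e_{A'}b)$, with values in $Y'\times H_1(A',\R)$. The map $(1-e_{A'})b$ factors locally through $\varphi$, so $\ker d\Psi\subset\ker db$. The target of $\Psi$ has real dimension $2r(A)=2\rf(A)$. Hence $\Psi$ is a submersion along the fibers of $\cX\to V$ at every point of $\cX^0$.

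Let $P'$ be a section of $A'$ that is a nonzero multiple of $e_{A'}P$. Let $W_n\subset\cX$ be the set of points where $nP'=0$ and where $\Psi$ is a submersion along the fiber. At a zero of $nP'$, the derivative of $nP'$ normal to the zero section is a nonzero multiple of $e_{A'}db$. So $W_n$ is a locally closed algebraic subset defined over $\Qbar$, and it is smooth over $V\times Y'$.

Rational vectors are dense in $H_1(A',\R)$, so some $W_n$ is nonempty. Its image in $V$ contains a dense open set $U$. For $\la\in U(\Qbar)$, the real-analytic map $\Psi|_{X_\la}$ is a submersion at one point, and so on a dense open set. Therefore $\bigcup_nW_n\cap X_\la$ is dense in $X_\la(\C)$, and each component of each $W_n\cap X_\la$ dominates $Y'$.

By \eqref{add} we have $\hh(x)\ge\hh(\varphi(x))$, with equality on every $W_n$. Both assertions follow.
\end{proof}

\begin{proposition}\label{dichotomy}
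Let $(A,P)$ be a pair over a family $\cX\to V$, defined over $\Qbar$. There are a dense open $U\subset V$ and constants $\eps>0$ and $B$ such that the following hold for all $\la\in U(\Qbar)$.
\begin{enumerate}
\item For $0\le t\le\eps$, the set $X_\la(t)$ is Zariski dense in $X_\la$, or it lies in a proper subvariety of degree $\le B$.
\item If $A$ has no nonzero isotrivial factor along $X_\la$, then $\essmin(X_\la)$ is $0$ or $\ge\eps$.
\item If $X_\la$ violates the Relative Bogomolov Conjecture, then it has a quotient that violates the conjecture and does not depend on $\la$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may shrink the family, and we may assume that $P$ generates $A$. The abelian subschemes $A'$ with $\rf(A/A')=0$ are closed under taking the identity component of an intersection. Let $A_+$ be the smallest of them. Then $\rf(A_+/A')>0$ for all $A'\subsetneq A_+$.

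On a very general fiber, $P$ generates $A/A_+$ and has Betti rank zero there. By Theorem \ref{gao}, the modular map of $A/A_+$ is constant on that fiber. After shrinking, it therefore factors through $V$. So $A/A_+$ is isotrivial along every fiber, and \eqref{add} becomes
$$\hh(x)=\hh_{A_+}(x)+c(\la),\qquad c(\la)\ge0.$$
It is thus enough to prove (1) for $A_+$. Under the hypothesis of (2) we have $A=A_+$. If $X_\la$ is small, then $c(\la)=0$, so $P$ is torsion in $A/A_+$ along $X_\la$, and $g_{X_\la}\le\dim A_+$.

Suppose first that $r(A_+)>\rf(A_+)$. By Theorem \ref{relative} and Lemma \ref{slice}, there is an $\eps>0$ such that, for $\la$ in a dense open set, the points of $X_\la$ with $\hh_{A_+}\le\eps$ lie in a proper subvariety of bounded degree. All three assertions follow.

Suppose now that $r(A_+)=\rf(A_+)$, and apply Lemma \ref{still} to $A_+$. There are $\eps>0$ and a proper closed subset $Z'\subset Y'$ such that, for each $t\in[0,\eps]$, the set $Y'(t)$ is dense or lies in $Z'$. Indeed, if $Y'$ is not small, we take $\eps<\essmin(Y')$. If $Y'$ is small, only $t=0$ needs to be considered. The subvarieties $\varphi^{-1}(Z')\cap X_\la$ are proper and have bounded degree, which gives (1). The essential minimum of $\hh_{A_+}$ on $X_\la$ equals $\essmin(Y')$, which gives (2).

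For (3), suppose that $X_\la$ is small. Then $Y'$ is small. If the pair over $Y'$ satisfies the conjecture, then $\dim Y'\ge\dim A_+/A'$, and so
$$\dim X_\la\ge\rf(A_+)=\dim Y'+\dim A'\ge\dim A_+\ge g_{X_\la}.$$
Hence $X_\la$ can violate the conjecture only if its quotient over $Y'$ does.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main4}]
The irreducible subvarieties of $\cA$ of dimension $d$ and degree $\le D$ are parametrized by a constructible subset of a Chow variety. Over a dense open part of any irreducible subvariety $V$ of this set, their smooth loci form a family, which carries the tautological pair. Apply Proposition \ref{dichotomy} to it, and repeat with the components of $V\setminus U$. The process stops after finitely many steps. Parts (2) and (3) of the proposition then give Theorem \ref{main4}.

Part (1) gives $\eps_d>0$ and $B_d$ such that, for each of these $X$ and each $t\le\eps_d$, the set $X(t)$ is dense or lies in a proper subvariety of degree $\le B_d$. In the second case we apply the same statement, with $B_d$ in place of $D$, to the components of that subvariety. Induction on $d$ proves Theorem \ref{main1}.
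\end{proof}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main3}]
Theorem \ref{main2} is a consequence of Theorem \ref{main3}. To prove the latter, let $V$ be an irreducible variety of dimension $\ell\ge1$ in the Chow variety, parametrizing irreducible subvarieties of $\fA_g$ of dimension $d<g$. By Noetherian induction, it suffices to prove the asserted bound for the simple $X_\la$ with $\la$ in a dense open subset of $V$. The finitely many points left at the end of the induction are the exceptions.

We may assume that the simple members are Zariski dense in $V$, and we shrink to obtain a family $\cX\to V$ with its tautological pair $(A,P)$. Some fiber is simple. So $A$ is simple, $P$ generates $A$, and $A$ is non-isotrivial along the general fiber. In particular $d\ge1$. The union of the $X_\la$ in $\fA_g$ has dimension $>d$, and $g>d$. Theorem \ref{gao} therefore gives
$$\rf(A)=d<r(A).$$
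By Theorem \ref{relative}, there are $m$ and $\eps_0>0$ such that $\sum_i\hh(x_i)\ge\eps_0$ on a dense open subset of $\cX^m_V$. This remains true for larger $m$, so we may take $m\ge2\ell$.

We claim that $\cX^m_V$ is non-degenerate. The factors $A_i$ are simple. They are pairwise non-isogenous, because $A_i$ varies when $x_i$ alone is moved. So the abelian subschemes of $\prod_iA_i$ are the partial products, and the section generates. A quotient with $k$ factors has a modular image of the same dimension $a_k$ as the image of $\cX^k_V$ in $\fA_g^k$. Clearly $a_k\ge kd$. For $k\ge\ell$ we have $a_k=kd+\ell$, since $\ell$ general points of a general $X_\la$ lie on only finitely many members of the family \cite[Proposition 2.1]{DMY}. For $k<\ell$ we have $(g-d)(m-k)\ge\ell$. In both cases
$$a_k+g(m-k)\ge md+\ell=\dim\cX^m_V,$$
and Theorem \ref{gao} proves the claim.

Theorem \ref{equi}(2) now gives $\sum_i\hh(x_i)\ge c_1h(X_\la)-c_2$ on a dense open subset of $\cX^m_V$. Combining the two lower bounds, we find $\eps>0$ such that
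$$\sum_{i=1}^m\hh(x_i)>m\,\eps\max\{1,h(X_\la)\}$$
outside a proper closed subset $Z\subset\cX^m_V$. The set
$$\Omega=\{x\in X_\la(\Qbar):\hh(x)\le\eps\max\{1,h(X_\la)\}\}$$
then satisfies $\Omega^m\subset Z$, and Lemma \ref{slice} completes the proof.
\end{proof}

\begin{thebibliography}{DGH2}

\bibitem[An]{An} Y. Andr\'e. Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part. {\em Compositio Math.} {\bf 82} (1992), 1--24.

\bibitem[ACZ]{ACZ} Y. Andr\'e, P. Corvaja, and U. Zannier. The Betti map associated to a section of an abelian scheme. {\em Invent. Math.} {\bf 222} (2020), 161--202.

\bibitem[DM1]{DM1} L. DeMarco and N. M. Mavraki. Variation of canonical height and equidistribution. {\em Amer. J. Math.} {\bf 142} (2020), 443--473.

\bibitem[DM2]{DM2} L. DeMarco and N. M. Mavraki. Elliptic surfaces and intersections of adelic $\R$-divisors. {\em J. Eur. Math. Soc.} {\bf 26} (2024).

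\bibitem[DMY]{DMY} L. DeMarco, N. M. Mavraki, and H. Ye. Bounded geometry for PCF-special subvarieties. Preprint, 2024.

\bibitem[DGH1]{DGH1} V. Dimitrov, Z. Gao, and P. Habegger. Uniformity in Mordell--Lang for curves. {\em Ann. of Math.} {\bf 194} (2021), 237--298.

\bibitem[DGH2]{DGH2} V. Dimitrov, Z. Gao, and P. Habegger. A consequence of the relative Bogomolov conjecture. {\em J. Number Theory} {\bf 230} (2022), 146--160.

\bibitem[Ga1]{Ga1} Z. Gao. Mixed Ax--Schanuel for the universal abelian varieties and some applications. {\em Compos. Math.} {\bf 156} (2020), 2263--2297.

\bibitem[Ga2]{Ga2} Z. Gao. Generic rank of Betti map and unlikely intersections. {\em Compos. Math.} {\bf 156} (2020), 2469--2509. arXiv:1810.12929.

\bibitem[GGK]{GGK} Z. Gao, T. Ge, and L. K\"uhne. The Uniform Mordell--Lang Conjecture. arXiv:2105.15085.

\bibitem[GH]{GH} Z. Gao and P. Habegger. The Relative Manin--Mumford Conjecture. arXiv:2303.05045.

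\bibitem[GK]{GK} Z. Gao and B. Klingler. The Ax--Schanuel conjecture for variations of mixed Hodge structures. arXiv:2101.10938.

\bibitem[HLY]{HLY} Z. Han, W. Luo, and J. Yu. Uniform Mordell--Lang conjecture for semiabelian varieties. arXiv:2609.17233.

\bibitem[Hu]{Hu} N. Hultberg. New gap principle for semiabelian varieties using globally valued fields. arXiv:2601.04972.

\bibitem[K\"u1]{Ku1} L. K\"uhne. Equidistribution in families of abelian varieties and uniformity. arXiv:2101.10272.

\bibitem[K\"u2]{Ku2} L. K\"uhne. The relative Bogomolov conjecture for fibered products of elliptic curves. arXiv:2103.06203.

\bibitem[MZ]{MZ} D. Masser and U. Zannier. Torsion points, Pell's equation, and integration in elementary terms. {\em Acta Math.} {\bf 225} (2020), 227--312.

\bibitem[MS]{MS} N. M. Mavraki and H. Schmidt. On the dynamical Bogomolov conjecture for families of split rational maps. arXiv:2201.10455.

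\bibitem[Ul]{Ul} E. Ullmo. Positivit\'e et discr\'etion des points alg\'ebriques des courbes. {\em Ann. of Math.} {\bf 147} (1998), 167--179.

\bibitem[Xu]{Xu} W. Xue. Equidistribution for semiabelian varieties over number fields. arXiv:2608.08262.

\bibitem[Yu]{Yu} X. Yuan. Arithmetic bigness and a uniform Bogomolov-type result. arXiv:2108.05625.

\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang. Adelic line bundles on quasi-projective varieties. arXiv:2105.13587.

\bibitem[Zh1]{Zh1} S.-W. Zhang. Equidistribution of small points on abelian varieties. {\em Ann. of Math.} {\bf 147} (1998), 159--165.

\bibitem[Zh2]{Zh2} S.-W. Zhang. Small points and Arakelov theory. {\em Doc. Math.}, Extra Vol. ICM II (1998), 217--225.

\end{thebibliography}

\end{document}
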